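\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}

\title{Ribbon growth of Young diagrams stays at bounded distance\\ from last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a Young diagram grow by adding and removing ribbons of bounded length, at rates which do not increase with the length. This is a finite range exclusion process with step initial data, and no exact solution is known once ribbons of more than one box are allowed. We prove that at each time the diagram can be coupled so as to contain the cluster of exponential last passage percolation, with the expected distance between the two boundaries bounded uniformly in time and position. This order is optimal. The exact random matrix formula for last passage percolation thus survives the loss of integrability, up to a bounded shift of the matrix size. We deduce Tracy--Widom asymptotics with error $O(t^{-1/3})$, and agreement of exponential moments up to a bounded factor.
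\end{abstract}

\section{Introduction}

\paragraph{Background.} Put independent mean one exponential weights on the boxes $(i,j)$, $i,j\ge1$, and let $L(i,j)$ be the largest weight of a directed path from $(1,1)$ to $(i,j)$. This is last passage percolation (LPP). Johansson~\cite[Prop.~1.4]{joh} proved that
\begin{equation}\label{eq:lue}
L(i,j)\ \overset{d}{=}\ \text{the largest eigenvalue of }XX^*,
\end{equation}
where $X$ is an $i\times j$ matrix of independent standard complex Gaussians. Such identities are exact at every finite size, and they come from the Robinson--Schensted--Knuth correspondence. Betea and Occelli~\cite{bo} use that correspondence to match inhomogeneous passage times with largest parts of plane partitions and with extreme points of Muttalib--Borodin ensembles, and they read off Gumbel, hard-edge and Tracy--Widom limits. In logarithmic variables, \eqref{eq:lue} is the homogeneous degeneration of their continuous model.

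These computations are believed to describe growth models with no algebraic structure as well. One wants to know how accurately they do so. Experiments~\cite{ts} and the solvable cases~\cite{ff} suggest that a height with fluctuations of order $t^{1/3}$ differs from its random matrix approximation by a model-dependent shift of order \emph{one}.

Exclusion processes are the standard test of this belief. The nearest neighbor process (ASEP) is solvable, and its scaling limits are known~\cite{tw,ach}. For longer jumps, Quastel and Valk\'o~\cite{qv} found the order of the diffusivity in the sense of Laplace transforms, and Dembo and Tsai~\cite{dt} treated weak asymmetry. Quastel and Sarkar~\cite{qs} approached convergence to the KPZ fixed point through an energy comparison with the totally asymmetric nearest neighbor process; see also~\cite{dz}. These works concern the leading order of the fluctuations. We know of no earlier estimate with bounded error for a non-solvable model of this class.

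\paragraph{Main contribution.} We prove such an estimate for all finite range exclusion processes with positive drift whose rates do not increase with the length of the jump. Started from step initial data, these are Young diagrams growing by ribbons. The diagram stochastically contains the LPP cluster (Prop.~\ref{prop:dom}). It exceeds the cluster by a bounded amount, and this holds locally in the height variable as well as on average (Thm.~\ref{thm:main}). The excess does not tend to zero (Prop.~\ref{prop:sharp}). Consequences for fluctuations and for exponential moments are in Theorems~\ref{thm:tw} and~\ref{thm:mgf}.

The proof places the model between two solvable ones, LPP and an ASEP with a large but fixed symmetric part. The probability of a diagram turns out to be a decreasing function on Young's lattice, and this gives a sign to every term of an interpolation formula. The upper comparison also needs a Harnack inequality for the \emph{gradient} of the ASEP semigroup. Its constant must be uniform in time and in the configuration, and much smaller than the symmetric rate (Lemma~\ref{lem:harnack}).

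Several ingredients have precedents. Interpolation between a finite range and a nearest neighbor process is the starting point of~\cite{qs}, and breaking long jumps into short ones goes back to the sector condition~\cite{var}. Comparing generators on monotone functions is classical~\cite{hp}. The count~\eqref{eq:diff} is the differential poset identity for ribbons~\cite{sta,fs}. The duality of Lemma~\ref{lem:dual} belongs to the family of~\cite{sch,cfg}, and its weight is the Hall--Littlewood Gibbs weight of~\cite{cd}; we verify it directly. The only exact formula we import for Thm.~\ref{thm:main} is an identity of Borodin and Olshanski~\cite{bol}.

\section{Main results}

\subsection{Ribbon growth and last passage percolation}

The \emph{profile} of a Young diagram $\lambda$ is
\[
h_\lambda(x)=|x|+2\,\#\{(i,j)\in\lambda:\ j-i=x\},\qquad x\in\Z .
\]
Thus $(i,j)\in\lambda$ if and only if $h_\lambda(j-i)\ge i+j$. Put a particle at $x+\frac12$ if $h_\lambda(x+1)<h_\lambda(x)$, and a hole otherwise. A \emph{$k$-ribbon} is a pair $\lambda\subset\mu$ such that $\mu/\lambda$ is connected, has $k$ boxes, and contains no $2\times2$ square. Adding it moves one particle $k$ steps to the right onto a hole, and raises the profile by $2$ at the $k$ integers jumped over.

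Fix $R\ge1$ and rates
\begin{equation}\label{eq:rates}
p_1\ge\dots\ge p_R\ge0,\qquad q_1\ge\dots\ge q_R\ge0,\qquad \sum_{k=1}^R k(p_k-q_k)=1,
\end{equation}
with $p_k=q_k=0$ for $k>R$. The last condition says that the drift is positive and fixes the unit of time. \emph{Ribbon growth} is the Markov chain $\lambda_t$ with $\lambda_0=\emptyset$ in which each addable $k$-ribbon is added at rate $p_k$ and each removable one is removed at rate $q_k$. Equivalently, particles jump by $+k$ at rate $p_k$ and by $-k$ at rate $q_k$, subject to exclusion. We write $h_t$ for the profile of $\lambda_t$.

The case where $p_1=1$ and all other rates vanish is \emph{corner growth}. It is realized by the LPP cluster
\[
\lambda^\circ_t=\{(i,j):\ L(i,j)\le t\},
\]
whose profile we denote by $h^\circ_t$.

\begin{prop}\label{prop:dom}
For every $t\ge0$ there is a coupling in which $\lambda_t^\circ\subset\lambda_t$ almost surely.
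\end{prop}

Our main result is a bound in the other direction.

\begin{thm}\label{thm:main}
There are constants $C,c>0$, depending only on the rates~\eqref{eq:rates}, such that for all $t\ge0$, $x\in\Z$ and $r\in x+2\Z$,
\begin{equation}\label{eq:main}
0\ \le\ \P(h_t(x)\ge r)-\P(h^\circ_t(x)\ge r)\ \le\ C\,\E\, e^{-c|h^\circ_t(x)-r|}.
\end{equation}
In particular, under the couplings of Prop.~\ref{prop:dom},
\begin{equation}\label{eq:mean}
\sup_{t\ge0}\ \sup_{x\in\Z}\ \E\,|h_t(x)-h_t^\circ(x)|<\infty .
\end{equation}
\end{thm}

The order of the error in~\eqref{eq:mean} is exact.

\begin{prop}\label{prop:sharp}
Unless $\lambda_t$ is corner growth itself, $\liminf_{t\to\infty}\big(\E h_t(0)-\E h^\circ_t(0)\big)>0$.
\end{prop}

\begin{rem}
We comment on the meaning and the scope of the theorem.
\begin{itemize}
\item Take $x=j-i$ and $r=i+j$. By~\eqref{eq:lue}, the theorem compares $\P((i,j)\in\lambda_t)$ with the probability that $XX^*$ has no eigenvalue above $t$. The error is controlled by the change in this probability when the size $(i,j)$ is replaced by $(i+k,j+k)$, with weights decaying exponentially in $|k|$.
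\item No limit is taken. The constants are the same in the bulk, near the axes and in the tails.
\item Monotonicity of the rates is essential to the proof. The couplings are for one time $t$ at a time. We do not treat analogues of the inhomogeneous weights of~\cite{bo}.
\end{itemize}
\end{rem}

\subsection{Tracy--Widom asymptotics and exponential moments}

Let $F_{\rm TW}$ be the Tracy--Widom GUE distribution function, and put
\[
\mu_{i,j}=(\sqrt i+\sqrt j)^2,\qquad \sigma_{i,j}=(\sqrt i+\sqrt j)\,(i^{-1/2}+j^{-1/2})^{1/3}.
\]

\begin{thm}\label{thm:tw}
Let $i,j\to\infty$ with $i/j\to\gamma\in(0,\infty)$, and let $t=\mu_{i,j}+\sigma_{i,j}\,\xi$. Uniformly for $\xi$ in compact sets,
\[
\P\big((i,j)\in\lambda_t\big)=F_{\rm TW}(\xi)+O(t^{-1/3}).
\]
\end{thm}

If all $q_k$ vanish, the left side is the distribution function of the time at which the box $(i,j)$ is covered. This time is the analogue of $L(i,j)$.

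\begin{thm}\label{thm:mgf}
There are $C,\theta_0>0$ such that for all $t\ge0$, $x\in\Z$ and real $\theta$ with $|\theta|\le\theta_0$,
\[
\left|\frac{\E\, e^{\theta h_t(x)}}{\E\, e^{\theta h^\circ_t(x)}}-1\right|\le C|\theta| .
\]
\end{thm}

\begin{rem}
For fixed small $\theta\ne0$ and $x$ in the bulk, the two expectations are exponentially large or small in $t$. So Thm.~\ref{thm:mgf} reaches the scale of large deviations, and it is accurate there up to a bounded factor. Also, under the coupling the difference in~\eqref{eq:main} equals $\P(h^\circ_t(x)<r\le h_t(x))$. A union bound therefore extends~\eqref{eq:main} to joint distribution functions at any number of positions.
\end{rem}

\section{Proofs}

If a profile $h$ has a local minimum at $y$, let $h^y$ be $h$ raised by $2$ at $y$. We call $e=(h,h^y)$ an \emph{edge} and write $\nabla_eG=\nabla_yG(h)=G(h^y)-G(h)$. A function is \emph{increasing} if all its gradients are non-negative, and \emph{decreasing} if they are all non-positive. We identify diagrams with their profiles and put $\langle f,G\rangle=\sum_\lambda f(\lambda)G(\lambda)$.

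Let $U_k$ and $V_k$ be the generators which add and remove $k$-ribbons at unit rate. Set
\[
\cL=\sum_k(p_kU_k+q_kV_k),\qquad \cA_s=(1+s)U_1+sV_1,\qquad \bar p=\sum_k kp_k,\qquad \bar q=\sum_k kq_k=\bar p-1 .
\]
For $s\ge0$, $\cA_s$ generates an ASEP, which is itself a ribbon growth satisfying~\eqref{eq:rates}. We write $P^s_u$ for its semigroup and $h^s_t$ for its profile started from $\emptyset$. The case $s=0$ is corner growth.

ASEP can be built from Poisson clocks. Each site has an \emph{up} clock of rate $1+s$, which flips the site if it is a local minimum, and a \emph{down} clock of rate $s$, which flips it if it is a local maximum. These updates preserve the order of profiles and commute with vertical shifts. In particular $P^s_u$ preserves increasing functions.

In all our chains the number of available moves is at most a constant times one plus the width and height of the diagram. These grow no faster than a Poisson process with bounded jumps. So there is no explosion and the total jump rate has all moments. This justifies the differentiations and rearrangements below.

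\subsection{A comparison formula}

\begin{lem}\label{lem:dec}
The law $f_t(\lambda)=\P(\lambda_t=\lambda)$ is a decreasing function of $\lambda$.
\end{lem}

\begin{proof}
We first show that two copies of the chain with profiles $h\le h'$ can be coupled so as to stay ordered. This uses only that $p_k$ and $q_k$ are non-increasing. The \emph{contact points}, where $h=h'$, cut the line into blocks. In each block the two configurations have the same number of particles. The $n$-th particle of $h'$ in the block is weakly to the right of the $n$-th particle of $h$, and the $n$-th hole of $h'$ is weakly to the left of the $n$-th hole of $h$.

Away from contact points $h'-h\ge2$. So the order is endangered only by right jumps of $h$, and left jumps of $h'$, between different blocks. Pair such a jump with the jump of the corresponding particle to the corresponding hole in the other copy. The latter is no longer, so its rate is at least as large, and it crosses the same contact points. Performing paired jumps together, and the excess rate alone, preserves the order.

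Next, let $\eta$ be the particle configuration of a diagram, and let $a_k,r_k$ be its numbers of addable and removable $k$-ribbons. Then
\begin{equation}\label{eq:diff}
a_k-r_k=\sum_v\big(\eta_v(1-\eta_{v+k})-\eta_{v+k}(1-\eta_v)\big)=\sum_v(\eta_v-\eta_{v+k})=k .
\end{equation}
Let $\tilde\lambda_t$ be the chain with the roles of $p_k$ and $q_k$ exchanged. A trajectory of $\lambda$ and its time reversal, seen as a trajectory of $\tilde\lambda$, have the same product of jump rates. By~\eqref{eq:diff}, the total rate out of any diagram is larger for $\lambda$ than for $\tilde\lambda$ by $\sum_k k(p_k-q_k)=1$. Hence
\[
f_t(\lambda)=e^{-t}\,\P(\tilde\lambda_t=\emptyset\mid\tilde\lambda_0=\lambda).
\]
This is decreasing in $\lambda$, by the coupling applied to $\tilde\lambda$.
\end{proof}

\begin{lem}\label{lem:form}
Each $k$-ribbon $\lambda\subset\mu$ can be assigned a chain of edges $e_1,\dots,e_k$ leading from $\lambda$ to $\mu$, in such a way that each edge of Young's lattice lies in the chains of exactly $k$ of the $k$-ribbons. For $f=f_u$ and any $G$ with bounded gradients,
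\begin{equation}\label{eq:form}
\langle f,(\cL-\cA_s)G\rangle=(\bar q-s)\sum_e|\nabla_ef|\,\nabla_eG+\sum_{k}\ \sum_{k\text{-ribbons}}\Big(p_k\sum_{i<j}+\,q_k\sum_{i>j}\Big)|\nabla_{e_i}f|\,\nabla_{e_j}G .
\end{equation}
\end{lem}

\begin{proof}
Write $1$ for a particle and $0$ for a hole. A $k$-ribbon changes a window of $k+1$ letters from $1w0$ to $0w1$. Do this by adjacent transpositions in three stages,
\[
1w0\ \to\ w10\ \to\ w01\ \to\ 0w1,
\]
and discard the transpositions of equal letters. Each remaining one is $10\to01$ and adds a box. There is one for each $0$ of $w$, one in the middle, and one for each $1$ of $w$. This defines the chain.

An edge is a word with a marked factor $10$, and $k$ windows contain this factor. If the window reads $w'\,10$, the edge is the middle step for $w=w'$. If it reads $w'\,10\,w''0$, the edge is a first stage step for $w=w'0w''$. If it reads $w'\,10\,w''1$, the edge is a third stage step for $w=w'1w''$. There are no other possibilities, since the last letter stays $0$ throughout the first stage and $1$ throughout the third. This proves the count.

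Let $\nu_0\subset\dots\subset\nu_k$ be the diagrams along a chain. By the count,
\begin{align*}
\langle f,(U_k-kU_1)G\rangle&=\sum_{k\text{-ribbons}}\sum_j\big(f(\nu_0)-f(\nu_{j-1})\big)\nabla_{e_j}G,\\
\langle f,(V_k-kV_1)G\rangle&=\sum_{k\text{-ribbons}}\sum_j\big(f(\nu_j)-f(\nu_k)\big)\nabla_{e_j}G .
\end{align*}
Also $\langle f,(U_1+V_1)G\rangle=-\sum_e\nabla_ef\,\nabla_eG$. Formula~\eqref{eq:form} follows from Lemma~\ref{lem:dec} and
\[
\cL-\cA_s=\sum_kp_k(U_k-kU_1)+\sum_kq_k(V_k-kV_1)+(\bar q-s)(U_1+V_1).\qedhere
\]
\end{proof}

Differentiating $u\mapsto\langle f_u,P^s_{t-u}G\rangle$ gives, for bounded $G$,
\begin{equation}\label{eq:duhamel}
\E G(h_t)-\E G(h^s_t)=\int_0^t\langle f_u,(\cL-\cA_s)P^s_{t-u}G\rangle\,du .
\end{equation}
The same holds for $G(h)=h(0)$, since the gradients of $P^s_uG$ then lie in $[0,2]$.

\begin{proof}[Proof of Prop.~\ref{prop:dom}]
Take $s=0$ and let $G$ be bounded and increasing. Every term of~\eqref{eq:form}, applied to $P^0_{t-u}G$, is non-negative. So $\E G(h_t)\ge\E G(h^\circ_t)$, and Strassen's theorem gives the coupling.
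\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:sharp}]
By~\eqref{eq:rates} we have $\bar q>0$ or $p_2>0$. Use~\eqref{eq:duhamel} with $s=0$ and $G(h)=h(0)$. In~\eqref{eq:form} keep only the edge from $\emptyset$ to the one-box diagram $\square$, and the two dominoes added to $\emptyset$. The integrand is then at least
\[
\big(f_u(\emptyset)-f_u(\square)\big)\Big(\bar q\,\cA_0P^0_{t-u}G(\emptyset)+p_2\,\cA_0P^0_{t-u}G(\square)\Big).
\]
The first factor is at least $\frac12$ for small $u$. The quantity $\cA_0P^0_vG(\nu)$ is twice the probability that corner growth started from $\nu$ has a local minimum at $0$ at time $v$. By Liggett's theorem~\cite{lig}, the particle configuration converges locally in law to the Bernoulli product measure of density $\frac12$. So this probability tends to $\frac14$.
\end{proof}

\subsection{A Harnack inequality for the ASEP}

For large $s$ the first term of~\eqref{eq:form} is negative. It outweighs the second if the gradients of $G$ on nearby edges are comparable up to a factor $o(s)$. We now construct test functions with this property.

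In this subsection $s\ge2$ and $\tau=s/(1+s)$, so that $\tau\ge\frac12$ and $(1-\tau)^{-1}=1+s$. Constants $C,c$ depend at most on $R$. Profiles $h,h'$ may be any translates of diagram profiles by vectors $(m,m')$ with $m+m'$ even. For $a\in\Z$ put
\[
Q(a)=\prod_{j>a}(1-\tau^j),\qquad F(a)=\sum_{n\in\Z}\tau^{|n|/2}Q(a+n).
\]
We have $Q(a)=0$ for $a<0$, and $Q(a)-Q(a-1)=\tau^aQ(a)$. Hence $F$ is bounded, and
\begin{equation}\label{eq:F}
Q(0)\,\tau^{|a|/2}\ \le\ F(a)-F(a-1)\ \le\ (1-\sqrt\tau)^{-1}\,\tau^{|a|/2}.
\end{equation}
Fix $x$ and $r\in x+2\Z$, and define the bounded increasing functions
\begin{equation}\label{eq:G}
G^{x,r}(h)=F\Big(\frac{h(x)-r}2\Big),\qquad G_0=\sum_{i\in\Z}2^{-|i|}G^{x+i,r+i},\qquad G_u=P^s_uG_0 .
\end{equation}

A \emph{dual profile} is a function $g$ such that $-g$ is a profile. Let $g_u$ be the process for which $-g_u$ evolves by $\cA_s$. Given $h$ and $g$, the \emph{gap} $d=(h-g)/2$ is integer valued, has steps in $\{0,\pm1\}$, and tends linearly to $+\infty$ at both ends. A \emph{descent from level $a$} is a site $z$ with $d(z)=a$ and $d(z+1)=a-1$. Put
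\[
D(h,g)=\prod_{\text{descents }z}\big(1-\tau^{d(z)}\big),\qquad S(h,g)=\sum_{\text{descents }z}\tau^{d(z)} .
\]
If $\min d<0$ there is a descent from level $0$, so that $D=0$ and $S\ge1$. In all cases
\begin{equation}\label{eq:DS}
\max(0,1-S)\le D\le e^{-S}.
\end{equation}
There is a descent from level $d(z)+1$ to the left of any site $z$. Therefore
\begin{equation}\label{eq:floor}
S(h,g)\ge\tau^{d(z)+1}\qquad\text{for every }z .
\end{equation}

\begin{lem}\label{lem:dual}
Let $h_u$ evolve by $\cA_s$. For deterministic $h_0,g_0$ we have $\E D(h_u,g_0)=\E D(h_0,g_u)$.
\end{lem}

\begin{proof}
Since $D$ is bounded, it suffices to check that the two generators act on it in the same way. We do so at each site $y$. If neither profile has a corner at $y$, nothing moves. If exactly one has, then $d(y-1)$ and $d(y+1)$ differ by one, and $d(y)$ equals one of them both before and after the flip. So $D$ does not change.

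If both have a corner, then $d(y-1)=d(y+1)=:a$. Call a profile low or high according as $y$ is a local minimum or maximum. The two steps next to $y$ contribute to $D$ the factor
\begin{equation}\label{eq:table}
\begin{array}{c|cc}
 & g\text{ low} & g\text{ high}\\ \hline
h\text{ low} & 1 & 1-\tau^{a}\\
h\text{ high} & 1-\tau^{a+1} & 1
\end{array}
\end{equation}
In each off-diagonal state, $h$ and $g$ flip at the same rate and either flip turns the factor into $1$. In each diagonal state, the required identity is $(1+s)\tau^{a+1}=s\tau^a$, which holds.
\end{proof}

The next inequality is uniform in time and in the profiles, but its constant is still too large in $s$.

\begin{lem}\label{lem:rough}
For all $u\ge0$ and all edges $(h,h^y)$ and $(h',h'^{y'})$,
\[
\nabla_{y'}G_u(h')\ \le\ C s^4\,16^{\,|y-y'|+\|h-h'\|_\infty}\ \nabla_yG_u(h).
\]
\end{lem}

\begin{proof}
We first study $K=P^s_uG^{x,r}$.

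\emph{Step 1: a formula for the gradient.} Let $g_0(z)=r-|z-x|$, and let $\pi$ be the law of $g_u$. By Lemma~\ref{lem:dec} for the ASEP, $\pi$ does not decrease when a local minimum of $g$ is raised. We have $D(h,g_0-2n)=Q\big(\frac{h(x)-r}2+n\big)$, so Lemma~\ref{lem:dual} gives
\[
K(h)=\sum_g\pi(g)\sum_n\tau^{|n|/2}D(h,g-2n).
\]
Let $\sum^*$ denote the sum over those $g$ which have a local maximum at $y$. Let $g^-$ be $g$ with this maximum flipped down, and put $a=d(y)+1$. Profiles $g$ without a corner at $y$ do not contribute to $\nabla_yK(h)$. By~\eqref{eq:table},
\[
\nabla_yK(h)={\sum}^*\big(\pi(g)-\tau\pi(g^-)\big)\,\tau^{a}\sum_n\tau^{|n|/2+n}D(h,g^--2n).
\]
The first factor lies between $(1-\tau)\pi(g)$ and $\pi(g)$.

Let $\psi(v)=\min(v^{-1/2},v^{-3/2})$ for $v>0$. This function is decreasing, and $\psi(v/A)\le A^{3/2}\psi(v)$ for $A\ge1$. Put $S^-=S(h,g^-)$ and $v_n=\tau^nS^-=S(h,g^--2n)$. Then
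\[
\min(v_n^{1/2},v_n^{3/2})\ \le\ \frac{\tau^{|n|/2+n}}{\psi(S^-)}\ \le\ \max(v_n^{1/2},v_n^{3/2}).
\]
By~\eqref{eq:DS}, the sum over $n$ is at most $Cs\,\psi(S^-)$. Keeping one $n$ with $v_n\in[\frac14,\frac12]$ shows that it is at least $c\,\psi(S^-)$. Finally $S(h,g)=S^-+\tau^a\le3S^-$ by~\eqref{eq:floor}. Writing $S=S(h,g)$, we obtain
\begin{equation}\label{eq:step1}
cs^{-1}{\sum}^*\pi(g)\,\tau^{d(y)}\psi(S)\ \le\ \nabla_yK(h)\ \le\ Cs\,{\sum}^*\pi(g)\,\tau^{d(y)}\psi(S).
\end{equation}

\emph{Step 2: removing the dependence on the steps of $h$.} We replace $S$ by
\[
\bar S=\sum_{\text{local maxima }z\text{ of }g}\tau^{d(z)},\qquad\text{and put}\qquad \Theta(h)={\sum}^*\pi(g)\,\tau^{d(y)}\psi(\bar S).
\]
We claim that
\begin{equation}\label{eq:step2}
cs^{-5/2}\,\Theta(h)\ \le\ \nabla_yK(h)\ \le\ Cs\,\Theta(h).
\end{equation}
Every descent lies in a maximal run of up steps of $g$, which ends at a local maximum $z$. The gap does not increase along the run, so its descents start from distinct levels above $d(z)$. Hence $S\le(1+s)\bar S$, and the lower bound follows from~\eqref{eq:step1}.

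For the upper bound, let $\mathcal F$ be the finite set of local minima $m\ne y$ of $h$ at which $g$ has a corner. Put $b_m=\tau^{d(m-1)}$ and $T=\sum_{m\in\mathcal F}b_m$. Then
\begin{equation}\label{eq:barS}
\bar S\le 3S+T .
\end{equation}
To see this, consider the run of up steps of $g$ ending at a local maximum $z$. If it contains a descent, the last one is from level $d(z)+1$. Such $z$ contribute at most $S/\tau\le2S$ to $\bar S$. Otherwise the run starts at a local minimum $m$ of $g$, with $d(m)=d(z)$, and $h$ steps up from $m$ to $m+1$. If $h$ also steps up from $m-1$ to $m$, the gap ascends there to level $d(z)$. Ascents to a level and descents from it are equally many, so such $z$ contribute at most $S$. In the remaining case $m\in\mathcal F$ and $b_m=\tau^{d(z)}$. This proves~\eqref{eq:barS}.

Now condition $\pi$ on the values of $g$ at all sites except the local minima $m\neq y$ of $h$. Local minima of $h$ are never adjacent. So this fixes $\mathcal F$, the $b_m$, and the values of $g$ at $y-1,y,y+1$. What remains random is $X\in\{0,1\}^{\mathcal F}$, where $X_m=1$ if $g$ is high at $m$. We have
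\[
S=S_0+\sum_{m\in\mathcal F}X_mb_m,
\]
where $S_0$ is the value at $X=0$, and $b_m\le2S_0$ by~\eqref{eq:floor}. The conditional law of $X$ has an increasing density with respect to the uniform law, while $\psi(S)$ is decreasing in $X$. By Harris's inequality, the conditional mean of $\psi(S)$ is at most its mean under the uniform law. Under that law, Hoeffding's inequality gives $\P(\sum X_mb_m<T/4)\le e^{-T/(16S_0)}$. The conditional mean of $\psi(S)$ is therefore at most
\[
\psi(S_0+T/4)+\psi(S_0)\,e^{-T/(16S_0)}\le C\,\psi(S_0+T).
\]
By~\eqref{eq:barS}, $\bar S\le4(S_0+T)$ for every $X$. So this is at most $C$ times the conditional mean of $\psi(\bar S)$. Together with~\eqref{eq:step1}, this proves~\eqref{eq:step2}.

\emph{Step 3: conclusion.} Suppose first that $y'=y$ and $\|h-h'\|_\infty=2j$. Replacing $h$ by $h'$ changes each of $\tau^{d(y)}$ and $\bar S$ by a factor of at most $2^j$. Thus $\Theta(h')\le8^j\Theta(h)$, and~\eqref{eq:step2} gives $\nabla_yK(h')\le Cs^48^j\,\nabla_yK(h)$. This holds for each term of~\eqref{eq:G}, hence for $G_u$.

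In general, use the translation $(\sigma h)(z)=h(z-1)+1$. It commutes with the dynamics, it satisfies $\|\sigma h-h\|_\infty\le2$, and $G^{x+1,r+1}(\sigma h)=G^{x,r}(h)$. The weights in~\eqref{eq:G} therefore give
\[
\nabla_{y'}G_u(h')\le2^{|y-y'|}\,\nabla_yG_u(\sigma^{y-y'}h').
\]
Apply the previous case to $h$ and $\sigma^{y-y'}h'$, with $j\le|y-y'|+\frac12\|h-h'\|_\infty$.
\end{proof}

Running the ASEP for a short extra time reduces the constant from a power of $s$ to a power of $\log s$. Let $\delta=10^{-4}$ and $M=R(R+1)/2$.

\begin{lem}\label{lem:harnack}
Let $e,e'$ be edges whose four profiles agree outside an interval $I$ of at most $R$ sites. For all $u\ge0$,
\[
\nabla_{e'}G_{u+\delta/s}\ \le\ C(\log s)^M\,\nabla_eG_{u+\delta/s}.
\]
\end{lem}

\begin{proof}
A \emph{word} is a finite sequence of up and down updates. It acts on pairs of profiles, first letter first.

There is a word $W$ of length at most $M$, with letters at sites of $I$, which takes $e$ to $e'$. Indeed, superpose the two particle configurations of an edge. Besides common particles $1$ and common holes $0$, there is one position $A$ occupied only in the lower profile, followed by one position $B$ occupied only in the upper one. On the $|I|+1$ positions adjacent to $I$, the edges $e$ and $e'$ are rearrangements of each other, both with $A$ to the left of $B$. Any two distinct adjacent symbols, other than the pair $A,B$, can be exchanged by one update. Sorting one arrangement into the other takes at most $M$ such exchanges.

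Let $\Psi$ be the random map given by the clocks during a time $\delta/s$, so that
\[
\nabla_eG_{u+\delta/s}=\E\big[G_u(\Psi h^y)-G_u(\Psi h)\big]\qquad\text{for }e=(h,h^y).
\]
The mean number of rings is at least $\delta$ for each clock and at most $3\delta$ for each site. Let $J\supset I$ be the interval strictly between the nearest sites without rings to the left and to the right of $I$. Updates inside $J$ commute with those outside. The rings in $J$ form a word $w$ which uses every site of $J\setminus I$. Let $\alpha(w)$ be the product of the mean numbers of rings of its letters, divided by $|w|!$. For $h_1\le h_2$ put
\[
\Lambda_J(h_1,h_2)=\E\big[G_u(\Psi h_2)-G_u(\Psi h_1);\ \text{no ring in $J$ or at its two neighbors}\big]\ge0 .
\]
Decomposing according to $J$ and $w$ gives
\begin{equation}\label{eq:words}
\nabla_eG_{u+\delta/s}=\sum_{J,w}\alpha(w)\,\Lambda_J(w\cdot e),
\end{equation}
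and likewise for $e'$. We split the sum for $e'$ at $|w|=n$.

For $|w|\le n$, let $Ww$ be $W$ followed by $w$. The map $(J,w)\mapsto(J,Ww)$ is an injection of the index set into itself. We have $(Ww)\cdot e=w\cdot e'$ and $\alpha(Ww)\ge(\delta/(n+M))^M\alpha(w)$. By~\eqref{eq:words}, these terms contribute at most $((n+M)/\delta)^M\,\nabla_eG_{u+\delta/s}$.

For $|w|>n$ we use Lemma~\ref{lem:rough}. The two profiles of $w\cdot e'$ are ordered, differ by at most $2$, and agree with $h$ outside $J$. So they are joined by a chain of at most $|J|$ edges. Each of these edges is within $|J|-1$ of $e$ in position and within $|J|+1$ in the supremum norm. This remains true after the updates outside $J$. Hence
\[
\Lambda_J(w\cdot e')\le Cs^4|J|\,256^{|J|}\Lambda_J(e)\le Cs^4|J|\,256^{|J|}\,\nabla_eG_{u+\delta/s}.
\]
If $|w|=m$, then $|J|\le m+R$ and there are at most $(m+1)^2$ choices of $J$. For each of them the sum of $\alpha(w)$ is at most $(3\delta(m+R))^m/m!\le e^R(3e\delta)^m$. Since $768e\delta<\frac14$, the terms with $|w|>n$ contribute at most $Cs^42^{-n}\,\nabla_eG_{u+\delta/s}$. Now take $n=\lceil4\log_2s\rceil$.
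\end{proof}

\subsection{The main theorem and its consequences}

Write $\Delta(x,r)$ for the difference of probabilities in~\eqref{eq:main}, and $\Delta^s(x,r)$ for the same difference with $h_t^s$ in place of $h_t$. Both are non-negative by Prop.~\ref{prop:dom}. We first bound $\Delta^s$.

\begin{lem}\label{lem:asep}
For each $s>0$ there is $C_s$ such that $\Delta^s(x,r)\le C_s\,\E\,\tau^{|h_t^\circ(x)-r|/2}$ for all $t,x,r$, where $\tau=s/(1+s)$.
\end{lem}

\begin{proof}
By transposition of diagrams we may assume $x\ge0$. Let $N^s=(h_t^s(x)-x)/2$ be the number of particles to the right of $x$. Borodin and Olshanski~\cite{bol} prove that for all $\zeta>0$,
\begin{equation}\label{eq:bol}
\E\prod_{i\ge0}\frac1{1+\zeta\tau^{N^s+i}}=\E\prod_{z\in Z}\frac1{1+\zeta\tau^z}.
\end{equation}
Here $Z\subset\Z_{\ge0}$ is the discrete Laguerre ensemble with parameters $(t,x+1)$.\footnote{The introduction of~\cite{bol} prints $i\ge1$. The case $t=0$, where $N^s=0$ and $Z=\Z_{\ge0}$, fixes the convention. A unit shift of $Z$ would not affect the argument.} In our unit of time its law does not depend on $s$. Taking $\zeta=\tau^{1/2-m}$ and $s\to0$ shows that $\min Z$ has the law of $N^0$.

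Let $F_1(a)=\prod_{i\ge0}(1+\tau^{a+i})^{-1}$ and $F_2(a)=(1+\tau^a)^{-1}$, and write $r=x+2m$. Take $\zeta=\tau^{-m}$ in~\eqref{eq:bol} and keep only the factor $z=\min Z$. This gives $\E F_1(N^s-m)\le\E F_2(N^0-m)$. Since $0\le F_2(a)-F_1(a)\le(1+s)\tau^{|a|}$,
\[
\sum_a\big(F_1(a)-F_1(a-1)\big)\Delta^s(x,r+2a)=\E F_1(N^s-m)-\E F_1(N^0-m)\le(1+s)\,\E\,\tau^{|N^0-m|}.
\]
All terms on the left are non-negative. Keep the one with $a=0$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
Let $H=C(\log s)^M$ be the constant of Lemma~\ref{lem:harnack}. Fix $s\ge2$ so large that
\[
\bar q+R(\bar p+\bar q)H\le s .
\]
This choice depends only on the rates, and constants may now depend on it. Given $x$ and $r$, put $G=G_{\delta/s}$, with the notation of~\eqref{eq:G}.

Apply~\eqref{eq:form} to $P^s_{t-u}G$. Any two edges of one chain satisfy the hypothesis of Lemma~\ref{lem:harnack}. So in the second term we may bound the gradient on $e_j$ by $H$ times the gradient on $e_i$. Each edge lies in the chains of $k$ of the $k$-ribbons, and we get
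\[
\langle f_u,(\cL-\cA_s)P^s_{t-u}G\rangle\le\big(\bar q-s+R(\bar p+\bar q)H\big)\sum_e|\nabla_ef_u|\,\nabla_eP^s_{t-u}G\le0 .
\]
By~\eqref{eq:duhamel},
\begin{equation}\label{eq:sandwich}
\E G(h_t)-\E G(h^\circ_t)\ \le\ \E G(h^s_t)-\E G(h^\circ_t).
\end{equation}

To bound the left side from below, couple $h^\circ_t\le h_t$ and run both for a time $\delta/s$ with the same ASEP clocks. Every term of $G_0$ gives a non-negative difference. Keep the term $i=0$, on the event that the site $x$ has no ring. By~\eqref{eq:F}, the left side of~\eqref{eq:sandwich} is at least $e^{-3\delta}Q(0)\,\Delta(x,r)$.

For the right side, put $a_i(h)=(h(x+i)-r-i)/2$ and $\kappa(h)=\tau^{|a_0(h)|/2}$. Since $|a_i-a_0|\le|i|$, we have $\tau^{|a_i|/2}\le2^{|i|/2}\kappa$. Lemma~\ref{lem:asep} then gives
\begin{equation}\label{eq:conv}
\sum_a\tau^{|a|/2}\Delta^s(x+i,r+i+2a)\le C\,\E\sum_a\tau^{|a|/2+|a_i(h_t^\circ)-a|}\le C\,2^{|i|/2}\,\E\kappa(h^\circ_t).
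\end{equation}
Summation by parts, with~\eqref{eq:F} and~\eqref{eq:conv}, yields
\[
\E G_0(h^s_t)-\E G_0(h^\circ_t)\le C\,\E\kappa(h_t^\circ)\qquad\text{and}\qquad\E\kappa(h^s_t)\le C\,\E\kappa(h^\circ_t).
\]
In a time $\delta/s$, each $a_i$ changes by at most a Poisson variable of mean $3\delta$. So $|G-G_0|\le C\kappa$, again by~\eqref{eq:F}. The right side of~\eqref{eq:sandwich} is thus at most $C\,\E\kappa(h^\circ_t)$, and
\[
\Delta(x,r)\le C\,\E\,\tau^{|h^\circ_t(x)-r|/4}.
\]
This is~\eqref{eq:main}. Under the coupling, $\E|h_t(x)-h_t^\circ(x)|=2\sum_r\Delta(x,r)$, and~\eqref{eq:mean} follows.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:tw}]
By~\eqref{eq:lue} and El Karoui's theorem~\cite{ek}, whenever $i/j\to\gamma$ we have
\begin{equation}\label{eq:ek}
\P\big(L(i,j)\le\mu_{i,j}+\sigma_{i,j}\xi\big)=F_{\rm TW}(\xi)+O(i^{-1/3}),
\end{equation}
uniformly for bounded $\xi$. (He obtains the error $O(i^{-2/3})$ with a centering and a scale which differ from ours by $O(1)$.)

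For $|k|\le i^{1/3}+1$ write $t=\mu_{i+k,j+k}+\sigma_{i+k,j+k}\,\xi_k$. The $\xi_k$ are bounded, and $\xi_{k+1}-\xi_k=O(i^{-1/3})$. Put $x=j-i$ and $r=i+j$. Since $F_{\rm TW}$ is smooth, \eqref{eq:ek} gives, for $|k|\le i^{1/3}$,
\[
\P\big(h^\circ_t(x)=r+2k\big)=\P\big(L(i+k,j+k)\le t\big)-\P\big(L(i+k+1,j+k+1)\le t\big)=O(i^{-1/3}).
\]
The right side of~\eqref{eq:main} is therefore $O(i^{-1/3})+O(e^{-2ci^{1/3}})$. Combine this with~\eqref{eq:ek}, and note that $t$ is of order $i$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:mgf}]
Let $|\theta|\le c/2$, with $c$ as in~\eqref{eq:main}. Summation by parts and~\eqref{eq:main} give
\[
\big|\E e^{\theta h_t(x)}-\E e^{\theta h_t^\circ(x)}\big|=|1-e^{-2\theta}|\sum_re^{\theta r}\Delta(x,r)\le C|\theta|\ \E\sum_re^{\theta r-c|h^\circ_t(x)-r|}\le C|\theta|\ \E e^{\theta h^\circ_t(x)}.\qedhere
\]
\end{proof}

\end{document}
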